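\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem*{SRE}{(SRE) Stable short-range entangled ground state}
\newtheorem*{QP}{(QP) Lowest quasi-particle band}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\gs}{\mathrm{gs}}
\newcommand{\hon}{h_{\mathrm{on}}}
\newcommand{\Pd}{\Pi_{\mathrm{d}}}
\newcommand{\Po}{\Pi_{\mathrm{od}}}
\DeclareMathOperator{\tr}{tr}
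\DeclareMathOperator{\ad}{ad}

\title{Adiabatic theory at fixed temperature\\ for gapped quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an adiabatic theorem for infinite, translation invariant quantum spin systems that holds at a fixed low temperature $T$, allows arbitrarily slow driving, and resolves the thermal excitations. It applies to inversion symmetric paths of gapped Hamiltonians with a stable short-range entangled ground state and a non-degenerate lowest quasi-particle band. The driven state follows the Gibbs state \emph{of the same entropy}, with an error that is smaller than the thermal energy density by a factor $T$. This factor is optimal. In particular, we derive the law of adiabatic cooling, that temperature divided by gap stays constant to leading order, from the Schr\"odinger equation. We assume neither ergodicity nor weak coupling. For weakly interacting systems we also obtain response theory, including its leading thermal term, uniformly in time and in the switching rate.
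\end{abstract}

\section{Introduction and main result}

The slow driving of gapped ground states is well understood. The spectral flow \cite{HW,BMNS} leads to adiabatic theorems with volume-independent errors, and these justify Kubo's formula and its higher orders \cite{BDF,Teu}.

At positive temperature, thermodynamics makes a different prediction: an isolated system stays in equilibrium, and its temperature moves so as to keep the entropy fixed. For a gapped system this means that the ratio of temperature and gap is nearly constant, see e.g.\ \cite{ZGRS}. Jak\v si\'c, Pillet and Tauber \cite{JPT} showed that constant entropy is necessary for an adiabatic theorem in translation invariant systems, and gave equivalent forms of such a theorem. Arguments for its validity usually rest on an ergodic hypothesis. This is the case in the rigorous theory of local perturbations \cite{AF} and in recent studies of extensive ones \cite{IBC,GD,Shi}.

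Two works on weakly interacting systems avoid this hypothesis. Write $\eta$ for the driving rate and $D$ for the dimension. Greenblatt, Lange, Marcelli and Porta \cite{GLMP} treat lattice fermions under a perturbation of size $\eps$ when $T\ll\eps^{-1}\eta^{D+2}$. Henheik, Lemm and Wessel \cite{HLW}, whose paper is our starting point, treat spin systems when $T\lesssim\eta^{D/(1-\alpha)}$, with $\alpha\in(0,1)$. Neither result allows $\eta\to0$ at fixed $T$ and $\eps$. Moreover, thermal effects in a system with gap $g$ have size about $\e^{-g/T}$, which is below the error bounds of both works. These bounds therefore cannot tell whether the temperature changes during the process.

Here we keep $T$ fixed, let $\eta$ be arbitrarily small, and determine the thermal part of the driven state.

\subsection{Main result}

We work on $\Z^D$ with local Hilbert space $\mathbb{C}^q$, directly in infinite volume. A self-adjoint \emph{density} $h$ defines the Hamiltonian $H=\sum_xh_x$, where $h_x$ is the translate of $h$ by $x$. An observable is \emph{even} if it is invariant under the inversion $x\mapsto-x$. A state is \emph{symmetric} if it is invariant under translations and inversion.

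Let $[0,1]\ni\lambda\mapsto h_\lambda$ be a $C^2$ path of even densities with a fixed finite range. Fix a smooth $f\colon\R\to[0,1]$ with $f(t)=0$ for $t\le-1$ and $f(t)=1$ for $t\ge0$. The driven state solves
\begin{equation}\label{eq:dyn}
\eta\,\frac{\dd}{\dd t}\,\omega_t(A)=\omega_t\big(\I[H_{f(t)},A]\big),
\end{equation}
where $\omega_{-1}$ is a symmetric equilibrium state of $h_0$ at inverse temperature $\beta=1/T$. We denote the ground state of $h_\lambda$ by $\omega^\gs_\lambda$ and its gap by $g_\lambda$. The size of thermal effects is measured by the initial \emph{thermal energy density}
\[
u:=\omega_{-1}(h_0)-\omega_0^\gs(h_0).
\]

Our two assumptions, stated in Section~\ref{sec:ass}, concern zero temperature only. Assumption (SRE) says that the ground state is a locally dressed product state, and that the energy grows linearly with the number of defects. Assumption (QP) says that the lowest excitations form a single band with a non-degenerate minimum.

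\begin{theorem}[Adiabatic theorem at fixed temperature]\label{thm:main}
Assume that $h_\lambda$ satisfies \textup{(SRE)} and \textup{(QP)} uniformly in $\lambda$. There is $\beta_0$ such that for all $\beta\ge\beta_0$ we have $u\asymp\beta^{-D/2}\e^{-\beta g_0}$, and $h_1$ has a symmetric equilibrium state with the same entropy density as $\omega_{-1}$. Let $\omega_1^\eq$ be any such state, $\beta_1$ its inverse temperature, and $A$ a local observable. Then:
\begin{itemize}
\item[(i)] There is a number $a(A)$, independent of $\beta$, such that
\begin{equation}\label{eq:cool}
\beta_1g_1=\beta g_0+O(1),\qquad \omega_1^\eq(A)=\omega_1^\gs(A)+a(A)\,\frac{u}{g_0}+O(Tu).
\end{equation}
\item[(ii)] For all $\eta\in(0,1]$, $t\ge0$ and $\Theta>0$,
\begin{align}
0\le\omega_t(h_1)-\omega_1^\eq(h_1)&\le C\,(Tu+\eta),\label{eq:work}\\
\Big|\frac1\Theta\int_t^{t+\Theta}\omega_{t'}(A)\,\dd t'-\omega_1^\eq(A)\Big|&\le C\,\Big(Tu+\eta+\frac\eta\Theta\Big).\label{eq:obs}
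\end{align}
\end{itemize}
The constants do not depend on $\beta$, $\eta$, $t$ or $\Theta$.
\end{theorem}

In \eqref{eq:cool}, $u/g_0$ is the initial density of quasi-particles, and $a(A)$ is the contribution of one quasi-particle at the bottom of the final band. So the theorem says that this density is an adiabatic invariant up to a relative error $O(T)$, although the dynamics need not conserve a particle number. The theorem also rules out the Gibbs state of $h_1$ at the \emph{initial} temperature. Its thermal energy is off by a factor of order $\e^{-\beta(g_1-g_0)}$.

Our second result concerns weakly interacting systems. Let $\hon$ act on one site, with eigenvalues $0=e_0<e_1=1<e_2\le\dots\le e_{q-1}$, and let
\begin{equation}\label{eq:weak}
h_\lambda=\hon+\Phi+\lambda V,
\end{equation}
where $\Phi$ and $V$ are even densities of range $R$. Unlike in \cite{HLW}, the interaction $\Phi$ need not be form bounded, so the ground state need not be a product. For small $\Phi$ and $V$, the level $e_1$ broadens into a band \cite{Yar}. Its dispersion $\E_\lambda(k)$ is constructed in Section~\ref{sec:weak}.

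\begin{theorem}[Response theory with its thermal term]\label{thm:resp}
There is $\delta>0$, depending on $D$, $R$ and $\hon$, with the following property. Let $\|\Phi\|,\|V\|\le\delta$, and suppose that each $\E_\lambda$ has a unique minimum, which is non-degenerate. Then \textup{(SRE)} and \textup{(QP)} hold uniformly in $\lambda$.

Moreover, let $\omega_t$ solve \eqref{eq:dyn} with $H_{\eps f(t)}$ in place of $H_{f(t)}$. Fix $m\in\mathbb{N}$, a local observable $A$, and $\varphi\in C_c^\infty((0,1))$ with $\int\varphi=1$. There are $\beta_0,\eta_0,C>0$ such that for all $\beta\ge\beta_0$, $\eta\in(0,\eta_0]$, $\eps\in[0,1]$ and $t_0\ge0$,
\begin{equation}\label{eq:resp}
\Big|\int\varphi(t-t_0)\,\omega_t(A)\,\dd t-\omega^\eq_\eps(A)\Big|\le C\,\eps\,(Tu+\eta^m).
\end{equation}
Here $\omega_\eps^\eq$ is the unique equilibrium state of $h_\eps$ at positive temperature with the entropy density of $\omega_{-1}$. The function $\eps\mapsto\omega^\eq_\eps(A)$ is real analytic.
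\end{theorem}

The Taylor coefficients of $\omega_\eps^\eq(A)$ are thus response coefficients of every order, up to the error in \eqref{eq:resp}. Differentiating at $\eps=0$ for fixed $\eta$ and $t_0$ shows that Kubo's first-order Duhamel term, averaged with $\varphi$, is within $C(Tu+\eta^m)$ of the first coefficient. Hence Kubo's formula describes the true response with its leading thermal term, however $\eps$ and $\eta$ are related.

\begin{rmk}[Examples]
The condition on $\E_\lambda$ is open, and it can be checked in first-order perturbation theory. It holds for the $XXZ$ model and the transverse Ising model in a strong field, in any dimension, with any sufficiently small even $V$. Strongly interacting examples for Theorem~\ref{thm:main} are given in Remark~\ref{rmk:ex}.
\end{rmk}

\begin{rmk}[Optimality and scope]
The error $Tu$ does not vanish as $\eta\to0$, and it cannot. In Section~\ref{sec:opt} we show that it is attained by the $XXZ$ model. We also show that \eqref{eq:work} fails without inversion symmetry. In contrast to \cite{GLMP,HLW}, we need translation invariance, and general observables are averaged over a time window. That window may have physical length $\Theta/\eta$ as short as $1/(Tu)$, independently of $\eta$. We do not treat degenerate band minima or topologically ordered phases.
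\end{rmk}

\subsection{About the proof}

As in \cite{HLW}, the argument is modular, and a bound on the low-energy density of states in the spirit of \cite{H07} plays a central role. However, we never compare the driven state with the ground state, and the light cone of the driven dynamics never enters. We follow the excess $X$ of the energy density over its minimum at the given entropy. This is a form of Yau's relative entropy method \cite{Yau}, and it starts from the energy balance used in \cite{JPT}.

That method normally needs ergodicity, in order to replace the generalized force $\partial_\lambda h_\lambda$ by a function of the energy. We use the band structure instead. Up to a constant and a time derivative, the force equals a multiple of the energy density plus a remainder $R$ that vanishes on the vacuum \emph{and at the bottom of the band}. Adding a fixed multiple of $R$ to the Hamiltonian changes neither the ground state nor the gap. We prove that it then raises the low-temperature pressure by at most a constant factor (Proposition~\ref{prop:eos}). By the variational principle, $R$ has expectation $O(X+Tu)$ in every translation invariant state, and Gr\"onwall's lemma closes the argument.

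Theorem~\ref{thm:resp} requires the same estimate to second order in the perturbation. We get it from a normal form of KAM type, modelled on \cite{DS}, and a low-temperature expansion in the tradition of \cite{BKU,DFF}.

\section{Mathematical setup}

\subsection{Observables and dynamics}

Let $\A$ be the quasi-local algebra and $\A_\Lambda$ the subalgebra of a finite set $\Lambda$. Let $B_r$ be the ball of radius $r$ around the origin. The algebra $\A_\infty$ of \emph{almost local} observables consists of those $A$ for which all norms
\[
\|A\|_j:=\|A\|+\sup_r\,(1+r)^j\operatorname{dist}(A,\A_{B_r})
\]
are finite. We use the following consequences of Lieb--Robinson bounds \cite{NSY,KS}.
\begin{itemize}
\item The dynamics $\tau_t$ of a finite-range Hamiltonian is continuous on $\A_\infty$, with bounds polynomial in $t$.
\item A time-dependent density that is bounded in $\A_\infty$ generates, in unit time, an automorphism that commutes with translations and is continuous on $\A_\infty$, as is its inverse. We call such automorphisms \emph{locally generated}.
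\end{itemize}
We write $a\asymp b$ if $cb\le a\le Cb$. Constants $c,C>0$ may change from line to line.

\subsection{Entropy and equilibrium states}

From now on, states are translation invariant unless stated otherwise. The entropy density $s(\omega)$ is affine and upper semicontinuous, and $|\Lambda|\,s(\omega)\le S(\omega|_{\A_\Lambda})$ for cubes $\Lambda$. The pressure
\begin{equation}\label{eq:var}
P(\beta,h):=\max_\omega\big(s(\omega)-\beta\,\omega(h)\big)
\end{equation}
is the limit of $|\Lambda|^{-1}\log\tr\e^{-\beta H_\Lambda}$. The maximizers are the \emph{equilibrium states}, and they are stationary \cite[Section~6.2]{BR}. If $h$ is even, symmetrizing a state changes neither its entropy nor its energy.

Finite-range dynamics, also time-dependent ones, conserve $s$ \cite{LanR,JPT}. So does every locally generated automorphism. Indeed, truncating the generator and using upper semicontinuity shows that $s$ cannot decrease, and the same applies to the inverse. Finally, $\omega([H,h])=0$ for every translation invariant state.

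\section{The equation of state at low temperature}\label{sec:ass}

Let $\Omega=\bigotimes_x|0\rangle$ and $n=1-|0\rangle\langle0|$. We state the assumptions for a single even, finite-range density $h$.

\begin{SRE}
There is a locally generated automorphism $\alpha$ such that $\omega^\gs=\langle\Omega,\alpha^{-1}(\cdot)\,\Omega\rangle$ is a ground state of $H$. For some $\gamma>0$, its GNS Hamiltonian $K$ satisfies
\[
K\ge\gamma N,\qquad N:=\sum_x\alpha(n_x),
\]
in the sense of quadratic forms.
\end{SRE}

We write $\Omega$ also for the GNS vector, and $g\ge\gamma$ for the gap of $K$. The bound $K\ge\gamma N$ is a Peierls condition. It excludes competing phases of the same energy density.

\begin{QP}
There is $\nu\in(0,\gamma]$ such that the spectral subspace $\HH_1$ of $K$ for $(0,g+\nu)$ is unitarily equivalent to $L^2(U)$, for a subset $U$ of the Brillouin zone, in the following way.
\begin{itemize}
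\item[(a)] Translation by $x$ acts as $\e^{\I k\cdot x}$, and $K$ acts as a function $\E(k)$.
\item[(b)] $U$ contains a ball of radius $c$ around a point $k_0$, and $\E(k)-g\asymp|k-k_0|^2$ on $U$.
\item[(c)] For some $b\in\A_\infty$, the component of $b\Omega$ in $\HH_1$ has modulus at least $c$ on $U$.
\end{itemize}
\end{QP}

Only the bottom of the band has to be isolated. For the creation of band states by local operators, as in (c), see \cite{Hae}. By (b) and (c), $g$ is bounded in terms of the energy of $b\Omega$. \emph{Uniformly in $\lambda$} means that all constants, and the norms of $b$ and of the generator of $\alpha$, are uniform. No regularity of $\alpha$ or $b$ in $\lambda$ is needed. Momentum integrals are always normalized by $(2\pi)^{-D}$.

\begin{rmk}[Strongly interacting examples]\label{rmk:ex}
Take spin $S$, let $\Omega$ be fully polarized, and let $M=\sum_x(S-S^3_x)$. Let $H=H'+gM$ with $g>0$, where $H'\ge0$ annihilates $\Omega$ and commutes with $M$. Suppose the one-magnon dispersion of $H'$ has a unique zero, which is non-degenerate. Then both assumptions hold with $\alpha=\mathrm{id}$ and $\gamma=\nu=g$. This covers all finite-range Heisenberg ferromagnets with a connected coupling graph, in any positive field.
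\end{rmk}

Fix a real even Schwartz function $w$ with $\int w=1$ whose Fourier transform is supported in $[-\nu/8,\nu/8]$. Following \cite{HW,BMNS}, we define for a local observable $A$
\[
\tilde A:=\int w(r)\,\tau_r(A)\,\dd r-\omega^\gs(A),\qquad B_A:=-\int w(r)\int_0^r\tau_{r'}(A)\,\dd r'\,\dd r .
\]
Both are almost local, and
\begin{equation}\label{eq:split}
A=\omega^\gs(A)+\tilde A+\I[H,B_A],\qquad \tilde A\,\Omega=0 .
\end{equation}
In particular $\omega(\tilde h)=\omega(h)-\omega^\gs(h)$ for every state. Put
\[
\varrho(\beta):=\beta^{-D/2}\e^{-\beta g}.
\]

\begin{prop}[Equation of state]\label{prop:eos}
Assume \textup{(SRE)} and \textup{(QP)}. There is $\beta_0$ such that
\begin{equation}\label{eq:eos1}
P(\beta,\tilde h)\asymp\varrho(\beta)\qquad\text{for }\beta\ge\beta_0 .
\end{equation}
For every even self-adjoint local $A$ there are $a(A)\in\R$ and $\theta_0>0$ such that $R_A:=\tilde A-\frac{a(A)}g\,\tilde h$ satisfies
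\begin{equation}\label{eq:eos2}
P(\beta,\tilde h\pm\theta_0R_A)\le C\varrho(\beta)\qquad\text{for }\beta\ge\beta_0 .
\end{equation}
The numbers $|a(A)|$, $1/\theta_0$ and $C$ are bounded in terms of the norm and support of $A$, the norm and range of $h$, and the constants in the assumptions.
\end{prop}

The proof is given in Section~\ref{sec:eos}.

\section{Proof of Theorem~\ref{thm:main} via the equation of state}

We first locate the isentropes.

\begin{lem}\label{lem:isen}
Consider a family of even Hamiltonians with ground state energy zero. Suppose their pressures satisfy $p_\lambda(\beta)\asymp\varrho_\lambda(\beta)=\beta^{-D/2}\e^{-\beta g_\lambda}$ for large $\beta$, uniformly in $\lambda$, with $g_\lambda\asymp1$. Take an equilibrium state at $\lambda=0$ and large $\beta$, with energy density $u$ and entropy density $s_0$. Then $u\asymp\varrho_0(\beta)$, and for each $\lambda$ there is a symmetric equilibrium state with entropy density $s_0$. Its inverse temperature $\beta_\lambda$ and energy density $u_\lambda$ satisfy
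\[
\beta_\lambda\asymp\beta,\qquad\beta_\lambda g_\lambda=\beta g_0+O(1),\qquad\varrho_\lambda(\beta_\lambda)\asymp u,\qquad \frac{u_\lambda}{g_\lambda}=\frac u{g_0}\big(1+O(T)\big).
\]
\end{lem}

\begin{proof}
An equilibrium state at $\beta$ with energy density $u$ gives $p(\beta')\ge p(\beta)+(\beta-\beta')u$. Taking $\beta'=\beta-1$, and then $\beta'=\beta+M$ with a large constant $M$, we find $u\asymp\varrho(\beta)$. Its entropy density is therefore
\begin{equation}\label{eq:ent}
s=\beta u+p=\beta u\,(1+O(T))\asymp\beta^{1-D/2}\e^{-\beta g}.
\end{equation}
Every subgradient of the convex function $p_\lambda$ comes from a symmetric equilibrium state. Hence the equilibrium entropies decrease with $\beta$ and fill an interval with lower end $0$. So $\beta_\lambda$ exists and is large. Comparing \eqref{eq:ent} at $\lambda$ and at $0$ gives first $\beta_\lambda\asymp\beta$, then $\beta_\lambda g_\lambda=\beta g_0+O(1)$, and then the other two claims.
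\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All states below are symmetric, so we may assume that $A$ is even and self-adjoint. Let $s_0=s(\omega_{-1})$, and let $\omega^\eq_\lambda$ be given by Lemma~\ref{lem:isen}. By \eqref{eq:var}, it attains
\[
e(\lambda):=\min\{\omega(h_\lambda):s(\omega)=s_0\}.
\]

\emph{Static estimate.} Let $\omega$ have entropy density $s_0$, and put $X=\omega(h_\lambda)-e(\lambda)\ge0$. Since $P(\beta_\lambda,\tilde h_\lambda)\ge0$,
\[
s_0-\beta_\lambda\,\omega(\tilde h_\lambda)=P(\beta_\lambda,\tilde h_\lambda)-\beta_\lambda X\ge-\beta_\lambda X .
\]
Using $\omega$ as a trial state in \eqref{eq:eos2} gives $\beta_\lambda\theta_0|\omega(R_A)|\le\beta_\lambda X+C\varrho_\lambda(\beta_\lambda)$. Thus
\begin{equation}\label{eq:R}
|\omega(R_A)|\le C(X+Tu).
\end{equation}
For $\omega=\omega_1^\eq$ we have $X=0$. Together with stationarity, \eqref{eq:split} and Lemma~\ref{lem:isen}, this proves (i). Applying \eqref{eq:R} to both $\omega$ and $\omega^\eq_\lambda$, we also get
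\begin{equation}\label{eq:static}
\big|(\omega-\omega^\eq_\lambda)(\tilde A)\big|\le C(X+Tu).
\end{equation}

\emph{Energy balance.} We have $s(\omega_t)=s_0$ for all $t$. Put
\[
X(t)=\omega_t(h_{f(t)})-e(f(t)),\qquad A_t=\tfrac{\dd}{\dd t}h_{f(t)} .
\]
The function $e(f(t))$ is a minimum of uniformly $C^1$ functions. It is therefore Lipschitz, and its derivative equals $\omega^\eq_{f(t)}(A_t)$ wherever it exists. Hence $\dot X=(\omega_t-\omega^\eq_{f(t)})(A_t)$ almost everywhere.

Decompose $A_t$ by \eqref{eq:split} with respect to $H_{f(t)}$, and write $B_t=B_{A_t}$. By Duhamel's formula and the Lieb--Robinson bound, $B_t$ is $C^1$ in norm. The commutator term vanishes in $\omega^\eq_{f(t)}$, and \eqref{eq:dyn} gives
\[
\omega_t\big(\I[H_{f(t)},B_t]\big)=\eta\,\frac{\dd}{\dd t}\big(\omega_t(B_t)\big)-\eta\,\omega_t(\dot B_t).
\]
Since $X(-1)=0$, integration and \eqref{eq:static} yield
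\[
X(t)\le C\int_{-1}^t\big(X(t')+Tu\big)\,\dd t'+C\eta,\qquad -1\le t\le0 .
\]
Gr\"onwall's lemma gives $X(0)\le C(Tu+\eta)$. For $t\ge0$ the energy is conserved, which proves \eqref{eq:work}.

For $t\ge0$, finally,
\[
(\omega_t-\omega^\eq_1)(A)=(\omega_t-\omega_1^\eq)(\tilde A)+\eta\,\tfrac{\dd}{\dd t}\omega_t(B_A).
\]
Averaging in time and using \eqref{eq:static} proves \eqref{eq:obs}.
\end{proof}

\section{Proof of Proposition~\ref{prop:eos}}\label{sec:eos}

We apply $\alpha^{-1}$ to all observables. This preserves almost locality, entropies and pressures. The ground state is then the product vector $\Omega$, and $N=\sum_xn_x$.

\subsection{Operators that annihilate the vacuum}

Let $F\in\A_\infty$ be self-adjoint with $F\Omega=0$. Take its partial expectation in $\Omega$ outside $B_r$, and then differences in $r$. This gives $F=\sum_{r\ge0}F^{(r)}$, where $F^{(r)}\in\A_{B_r}$ is self-adjoint, annihilates $\Omega$, and has rapidly decaying norm. In particular,
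\begin{equation}\label{eq:Fr}
\pm F^{(r)}\le\|F^{(r)}\|\sum_{y\in B_r}n_y .
\end{equation}
So the quadratic form $\mathbf F:=\sum_xF_x$ converges absolutely on the form domain of $N$, and $\pm\mathbf F\le CN$. For $F=\tilde h$ this form is $K$. Indeed, $\sum_x\tilde h_x$ generates the same derivation as $H$ and annihilates $\Omega$, and $\A_\infty\Omega$ is a core for $K$.

Let $\Lambda$ be a cube of side $L$. Let $P_\Lambda$ project onto the vectors that equal $\Omega$ outside $\Lambda$, and regard $F_\Lambda:=P_\Lambda\mathbf FP_\Lambda$ as an element of $\A_\Lambda$. At most $C(1+r)^DL^{D-1}$ translates of $B_r$ meet both $\Lambda$ and its complement. By \eqref{eq:Fr}, every state therefore satisfies
\begin{equation}\label{eq:box}
|\Lambda|\,\omega(F)\ge\omega\big(F_\Lambda-CL^{-1}N_\Lambda\big),\qquad N_\Lambda:=\sum_{x\in\Lambda}n_x .
\end{equation}
The boundary error is proportional to the density of defects, which is what allows us to resolve exponentially small pressures. By the finite-volume Gibbs variational principle,
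\begin{equation}\label{eq:Pbox}
P(\beta,F)\le|\Lambda|^{-1}\log\tr\exp\big(-\beta(F_\Lambda-CL^{-1}N_\Lambda)\big).
\end{equation}

Taking $F=\tilde h$ and $L\to\infty$ in \eqref{eq:box} gives $\omega(\tilde h)\ge\gamma\,\omega(n)$. So $\omega^\gs$ is the only state of minimal energy density, and it is inversion invariant. Inversion is then implemented by a unitary that commutes with $K$ and reverses momentum. Hence $\E$ is even, and (QP)(b) forces $k_0=-k_0$ in the Brillouin zone.

\subsection{The remainder vanishes at the bottom of the band}

Choose a smooth $\chi$ with support in $(0,g+\nu)$ that equals $1$ on $[g,g+\nu/2]$. Then $\phi:=\chi(K)b\Omega$ lies in $\HH_1$. It has the form $b'\Omega$, where $b'\in\A_\infty$ is a time average of $b$ and $\omega^\gs(b')=0$. Its wave function $\zeta$ satisfies $|\zeta|\ge c$ on $U_1:=\{\E\le g+\nu/2\}$, and $U_1$ contains a ball around $k_0$.

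Let $\phi_x$ be the translates of $\phi$. The Fourier coefficients $\langle\phi,\phi_x\rangle$ of $|\zeta|^2$ decay rapidly. So $|\zeta|^2$, extended by zero, is smooth.

\begin{lem}\label{lem:op}
For even self-adjoint local $A$ there is $a(A)\in\R$ such that $\pm\mathbf R_A\le C(K-g)$ on $\Omega^\perp$.
\end{lem}

\begin{proof}
On $\HH_1$, the form $\sum_y\tilde A_y$ is bounded and commutes with translations and inversion. It is thus multiplication by a bounded even function $\hat a(k)$. The Fourier coefficients of $\hat a\,|\zeta|^2$ are $\sum_y\langle b'\Omega,\tilde A_yb'_x\Omega\rangle$. Since $\tilde A_y\Omega=0$, we can replace either product of $\tilde A_y$ with a neighbouring factor by a commutator. Each summand therefore decays rapidly in $\max(|y|,|x-y|)$, and the sum decays rapidly in $x$.

It follows that $\hat a$ is smooth near $k_0$. It is even and $k_0=-k_0$, so $\nabla\hat a(k_0)=0$. Put $a(A):=\hat a(k_0)$. On $\HH_1$, the form $\mathbf R_A$ is then multiplication by
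\[
\hat a-a(A)\E/g=O(|k-k_0|^2)=O(\E-g).
\]

Split $\psi\perp\Omega$ as $\psi_1+\psi_2$, according to whether $K<g+\nu/2$ or not. The bound holds for $\psi_1$ by the last display. It holds for $\psi_2$ because $\pm\mathbf R_A\le CK$, and $K\le C(K-g)$ on that subspace. The cross term vanishes. Indeed, each translate of $R_A$ changes the energy by at most $\nu/8$, so only the part of $\psi_2$ in $\HH_1$ can contribute. That part and $\psi_1$ have disjoint momentum supports.
\end{proof}

\subsection{Upper bound on the pressure}

Let $F=\tilde h+\theta R_A$ with $|\theta|\le\theta_0$. For small $\theta_0$, Lemma~\ref{lem:op} gives $\mathbf F\ge g+\frac12(K-g)$ on $\Omega^\perp$. Choose $L=\lceil\beta\rceil$. Since $N\le K/\gamma$, we have for large $\beta$
\[
\mathbf F-CL^{-1}N\ge g-C/\beta+\tfrac14(K-g)\qquad\text{on }\Omega^\perp .
\]
Let $(\mu_j,v_j)$ be the eigenvalues and orthonormal eigenvectors of $P_\Lambda KP_\Lambda$ on the orthogonal complement of $\Omega$ in the range of $P_\Lambda$. With $\beta'=\beta/4$, \eqref{eq:Pbox} gives
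\begin{equation}\label{eq:sum}
P(\beta,F)\le C\,\e^{-\beta g}\,|\Lambda|^{-1}\sum_j\e^{-\beta'(\mu_j-g)} .
\end{equation}

We first bound the density of states. Put $\beta''=\gamma^{-1}\log(q|\Lambda|)$. By (SRE),
\[
\sum_j\e^{-\beta''\mu_j}\le\tr\e^{-\beta''\gamma N_\Lambda}\le(1+|\Lambda|^{-1})^{|\Lambda|}\le\e .
\]
So at most $\beta^C$ eigenvalues lie below $g+\nu/2$. The other eigenvalues contribute at most $\beta^C\e^{-\beta'\nu/2}$ to the sum in \eqref{eq:sum}.

For the low eigenvalues we use Jensen's inequality. With $\hat v_j$ the component of $v_j$ in $\HH_1$,
\[
\e^{-\beta'(\mu_j-g)}\le\langle v_j,\e^{-\beta'(K-g)}v_j\rangle\le\int_{U_1}\e^{-\beta'(\E-g)}|\hat v_j|^2\,\dd k+\e^{-\beta'\nu/2}.
\]
We have $\bar\zeta(k)\hat v_j(k)=\sum_x\e^{\I k\cdot x}\langle\phi_x,v_j\rangle$. For $k\in U_1$, Bessel's inequality gives
\[
\sum_j|\hat v_j(k)|^2\le C\,\Big\|\sum_x\e^{-\I k\cdot x}P_\Lambda\phi_x\Big\|^2\le C|\Lambda| .
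\]
To see the last step, note that the sites within distance $L$ of $\Lambda$ contribute a vector of squared norm at most $C|\Lambda|\sup|\zeta|^2$. For the other sites, $\|P_\Lambda\phi_x\|$ decays rapidly in $\operatorname{dist}(x,\Lambda)$, because $b'$ is almost local and $\phi\perp\Omega$.

By (QP)(b), $\int_{U_1}\e^{-\beta'(\E-g)}\dd k\le C\beta^{-D/2}$. Inserting these bounds in \eqref{eq:sum} gives $P(\beta,F)\le C\varrho(\beta)$. This proves \eqref{eq:eos2} and the upper bound in \eqref{eq:eos1}.

\subsection{Lower bound on the pressure}

Let $\ell=\lceil\sqrt\beta\,\rceil$ and $0\ne\xi\in C_c^\infty((-1,1)^D)$. The wave packet
\[
v'=\ell^{-D/2}\sum_x\e^{-\I k_0\cdot x}\,\xi(x/\ell)\,\phi_x
\]
has momentum spread $O(1/\ell)$ around $k_0$. Thus $\|v'\|\asymp1$ and $\langle v',(K-g)v'\rangle\le C/\beta$. Replace $b'$ by an approximation in $\A_{B_\ell}$ with zero vacuum expectation. This changes $v'$ by $O(\ell^{-\infty})$ in the form norm of $N$. After normalizing, we obtain $v\perp\Omega$ that is excited only in $[-2\ell,2\ell]^D$ and has $\langle v,Kv\rangle\le g+C/\beta$.

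Tile $\Z^D$ by cubes of side $6\ell$. In each cube, independently, place a translate of $v$ with probability $\pi$ and the vacuum otherwise. The entropy per cube is at least $\pi\log(1/\pi)$. A term $\tilde h^{(r)}_x$ with $r<\ell/2$ meets at most one packet. By \eqref{eq:Fr}, the remaining terms contribute $O(\pi\ell^{-\infty})$ per cube. So the energy per cube is at most $\pi(g+C_1/\beta)$. Average this state over translations and take $\pi=\e^{-\beta g-C_1-1}$. Then \eqref{eq:var} gives $P(\beta,\tilde h)\ge\pi(6\ell)^{-D}\ge c\varrho(\beta)$. \qed

\section{Weak interactions: Proof of Theorem~\ref{thm:resp}}\label{sec:weak}

\subsection{Normal form}

Let $|0\rangle,\dots,|q-1\rangle$ be the eigenbasis of $\hon$. Put $\gamma_0=\min(1,e_2-1)$, with $\gamma_0=1$ if $q=2$. A \emph{monomial} is an operator
\[
\mathfrak m=\bigotimes_{x\in Y}|\sigma_x\rangle\langle\sigma'_x|,\qquad(\sigma_x,\sigma_x')\ne(0,0),
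\]
with finite non-empty support $Y=Y(\mathfrak m)$. Let $|\mathfrak m|$ be the least size of a connected set containing $Y$, and put $e(\sigma)=\sum_xe_{\sigma_x}$. Monomials and the identity form a basis of the local algebra.

We identify densities whose terms differ by translations. A density is then a sum $\Psi=\Psi_0+\sum\Psi(\mathfrak m)\,\mathfrak m$ over translation classes, with $\Psi_0$ a constant. We set
\[
\|\Psi\|_\kappa=|\Psi_0|+\sum|\Psi(\mathfrak m)|\,\e^{\kappa|\mathfrak m|},\qquad\|\Psi\|'_\kappa=\sum|Y(\mathfrak m)|\,|\Psi(\mathfrak m)|\,\e^{\kappa|\mathfrak m|}.
\]
In this section, $[\Psi,\Psi']$ denotes the density of the commutator of the two Hamiltonians.

If two monomials overlap in $j\ge1$ sites, their product is a signed sum of at most $q^j$ basis elements, each of size at most $|\mathfrak m|+|\mathfrak m'|-j$. For $\kappa\ge\log q$ this gives $\|[\Psi,\Psi']\|_\kappa\le2\|\Psi\|'_\kappa\|\Psi'\|'_\kappa$. Also $\|\Psi\|'_{\kappa-r}\le\|\Psi\|_\kappa/(\e r)$. Losing $r/j$ in each of $j$ commutators, we obtain for $\kappa-r\ge\log q$
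\begin{equation}\label{eq:ad}
\frac1{j!}\,\|\ad_B^j\Psi\|_{\kappa-r}\le\big(2\|B\|'_\kappa/r\big)^j\,\|\Psi\|_\kappa .
\end{equation}

Constants are called \emph{block-diagonal}, and so are monomials with $e(\sigma)=e(\sigma')=1$ or with $e(\sigma),e(\sigma')>1$. All other monomials are \emph{off-diagonal}. Let $\Pd$ and $\Po$ be the corresponding projections. An off-diagonal monomial is an eigenvector of $\ad_{\hon}$, and its eigenvalue satisfies $|e(\sigma)-e(\sigma')|\ge\gamma_0|Y|/3$.

Let $Z$ be block-diagonal with $\|Z\|'_\kappa\le\gamma_0/12$, and let $W$ be off-diagonal. The linear part of the map $B\mapsto\ad_{\hon}^{-1}(W+\Po[B,Z])$ has norm at most $1/2$ in $\|\cdot\|_\kappa'$. So there is a unique off-diagonal $B$ with
\begin{equation}\label{eq:hom}
\Po[B,\hon+Z]=-W,\qquad\|B\|'_\kappa\le6\|W\|_\kappa/\gamma_0 .
\end{equation}
It depends analytically on $Z$ and $W$. It is even if they are even, and anti-self-adjoint if they are self-adjoint.

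\begin{lem}[Normal form]\label{lem:nf}
Let $\kappa\ge\log q$ and let $\|\Psi\|_{\kappa+2}$ be small enough, depending on $\gamma_0$. There are off-diagonal $B_j$ with $\sum_j2^j\|B_j\|'_\kappa\le C\|\Psi\|_{\kappa+2}$ such that $\mathcal U=\lim_j\e^{\ad B_j}\cdots\e^{\ad B_0}$ is bounded from $\|\cdot\|_{\kappa+1}$ to $\|\cdot\|_\kappa$, and
\[
\mathcal U(\hon+\Psi)=\hon+Z,\qquad \|Z-\Pd\Psi\|_\kappa+\|Z-\Pd\Psi\|_\kappa'\le C\|\Psi\|_{\kappa+2}^2,
\]
with $Z$ block-diagonal. All these objects are analytic in $\Psi$, and evenness is preserved. If $\Psi$ is self-adjoint, $\mathcal U$ is a locally generated automorphism.
\end{lem}

The proof is in Appendix~\ref{app:nf}.

A block-diagonal $Z$ without constant term annihilates $\Omega$. It preserves the one-particle space, spanned by the vectors $|1\rangle\langle0|_x\Omega$, and its orthogonal complement. On the one-particle space it acts by a Fourier multiplier $\hat Z(k)$, whose $C^2$ norm is at most $C\|Z\|_\kappa$. Each class of monomials has at most $j$ translates that act non-trivially on a configuration with $j$ excited sites. For self-adjoint $Z$, Schur's test therefore gives $\pm\sum_xZ_x\le\|Z\|_0N$.

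Fix $\kappa_*=3+\log(2Dq)$. Apply Lemma~\ref{lem:nf} with $\kappa=\kappa_*+3$ to $\Psi=\Phi+\lambda V$, $|\lambda|\le2$, and discard the constant in the resulting $Z(\lambda)$. We choose $\delta$ so small that both norms of $Z(\lambda)$ are at most $\gamma_0/24$. The dispersion in Theorem~\ref{thm:resp} is
\[
\E_\lambda=1+\hat Z(\lambda).
\]
Assumption (SRE) holds with $\alpha=\mathcal U^{-1}$ and $\gamma=1/2$. On the complement of the vacuum and the one-particle space, $K\ge(1-\gamma_0/4)(1+\gamma_0)\ge g_\lambda+\gamma_0/4$. So (QP) holds with $\nu=\gamma_0/4$ and $b=\alpha(|1\rangle\langle0|)$. Uniformity in $\lambda$ follows by compactness. This proves the first claim of the theorem.

\subsection{Second-order static estimates}

\begin{lem}[Low-temperature expansion]\label{lem:clu}
For large $\beta$, the pressure extends to an analytic function of complex block-diagonal $Z$ with $Z_0=0$ and $\|Z\|_{\kappa_*}<\gamma_0/4$. It satisfies
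\[
\Big|P(\beta,\hon+Z)-\int\e^{-\beta(1+\hat Z(k))}\,\dd k\Big|\le C\,\e^{-\beta(1+\gamma_0/2)} .
\]
\end{lem}

The proof is in Appendix~\ref{app:clu}. The error is exponentially smaller than $\varrho(\beta)$.

Let $\mathsf K=\hon+Z$ be even and self-adjoint, with both norms of $Z$ at most $\gamma_0/12$ at $\kappa_*+2$. Assume that its dispersion $\E$ has a unique minimum $g=\E(k_0)$, which is non-degenerate. Then $P(\beta,\mathsf K)\asymp\varrho(\beta)$ by Lemma~\ref{lem:clu}. Let $\omega^\eq$ be an equilibrium state at $\beta$, and let $\omega$ have the same entropy density. Put $\Delta=\omega-\omega^\eq$ and $X=\Delta(\mathsf K)\ge0$. We claim that
\begin{align}
|\Delta(Z')|&\le C\,\|Z'\|_{\kappa_*}\big(X+\sqrt{XT\varrho}\,\big),\label{eq:s1}\\
|\omega(\I[B,\mathsf K])|&\le C\,\|B\|_{\kappa_*+1}\sqrt X\label{eq:s2}
\end{align}
for even self-adjoint block-diagonal $Z'$ and self-adjoint $B$.

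For \eqref{eq:s1}, normalize $Z'$ and write it as a constant plus a multiple of $\mathsf K$ plus $R$, where $R_0=0$ and $\hat R(k_0)=0$. By evenness, $|\hat R|\le C(\E-g)$. Lemma~\ref{lem:clu} then gives $|P(\beta,\mathsf K+\theta R)|\le C\varrho$ for complex $|\theta|\le2\theta_0$, with $\theta_0$ a small constant. The derivative at $\theta=0$ is $-\beta\omega^\eq(R)$. By Cauchy's estimate,
\[
P(\beta,\mathsf K+\theta R)\le P(\beta,\mathsf K)-\beta\theta\,\omega^\eq(R)+C\theta^2\varrho\qquad\text{for real }|\theta|\le\theta_0 .
\]
Using $\omega$ as a trial state, we get $|\Delta(R)|\le X/\theta+C\theta T\varrho$ for $0<\theta\le\theta_0$. Optimizing in $\theta$ proves \eqref{eq:s1}.

Inequality \eqref{eq:s2} is a quantitative form of passivity \cite{PW}. Normalize $B$ and evolve $\omega$ with it for a short time $\theta$. The entropy is unchanged, so the energy stays at least $\omega^\eq(\mathsf K)$. By \eqref{eq:ad}, $X+\theta\,\omega(\I[B,\mathsf K])+C\theta^2\ge0$ for small $|\theta|$. Since $X$ is bounded, \eqref{eq:s2} follows.

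\subsection{Dynamics}

\emph{Moving frame.} We use the usual superadiabatic iteration \cite{BDF,Teu}, here for the vacuum and the band together. Conjugation by a time-dependent $\e^{\ad B_t}$ turns the generator $h(t)$ of \eqref{eq:dyn} into
\begin{equation}\label{eq:frame}
\e^{\ad B_t}h(t)+\I\eta\int_0^1\e^{r\ad B_t}\dot B_t\,\dd r .
\end{equation}
Apply this to the factors of $\mathcal U$ at $\lambda=\eps f(t)$. The derivatives $\partial_\lambda B_j$ are controlled by Cauchy's estimate, so the resulting series converges. Up to a constant, the new generator has the form
\begin{equation}\label{eq:ind}
\hon+Z^{(j)}_t+\eta^jW_t^{(j)}
\end{equation}
with $j=1$, where $Z^{(j)}$ is block-diagonal and $W^{(j)}$ is off-diagonal. Both $W_t^{(j)}$ and $\eta^{-1}\big(Z_t^{(j)}-Z(\eps f(t))\big)$ are $O(\eps)$, with all their $t$-derivatives, and vanish for $t\notin(-1,0)$.

Given \eqref{eq:ind}, let $B_t$ solve \eqref{eq:hom} for $Z_t^{(j)}$ and $W_t^{(j)}$, and conjugate by $\e^{\eta^j\ad B_t}$. By \eqref{eq:ad} and \eqref{eq:frame}, the off-diagonal part becomes $O(\eps\eta^{2j}+\eps\eta^{j+1})$. So \eqref{eq:ind} holds for $j+1$, with the same properties and an arbitrarily small loss in $\kappa$, if $\eta$ is small enough.

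After $m$ steps the generator is $\mathsf K_t+\eta^{m+1}W_t$, with $\mathsf K_t$ block-diagonal and $\|\dot{\mathsf K}_t\|_{\kappa_*+2},\|W_t\|_{\kappa_*+2}\le C\eps$. The dispersion of $\mathsf K_t$ is even and $O(\eta)$-close in $C^2$ to $\E_{\eps f(t)}$. For small $\eta$ it thus has a unique non-degenerate minimum, and \eqref{eq:s1} and \eqref{eq:s2} apply. For $t\le-1$ and $t\ge0$, the frame is the static one of Lemma~\ref{lem:nf}.

\emph{Energy balance.} We keep writing $\omega_t$ for the state in the moving frame. Its entropy density is $s_0$. Let $\omega_t^\eq$ be the isentropic equilibrium state of $\mathsf K_t$ from Lemma~\ref{lem:isen}. Put $\Delta_t=\omega_t-\omega_t^\eq$ and $X(t)=\Delta_t(\mathsf K_t)$. As in the proof of Theorem~\ref{thm:main}, for almost every $t$,
\[
\dot X=\Delta_t(\dot{\mathsf K}_t)+\eta^m\omega_t(\I[W_t,\mathsf K_t])\le C\eps\big(X+\sqrt X\,(\sqrt{Tu}+\eta^m)\big).
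\]
Apply Gr\"onwall's lemma to $\sqrt{X+r}$ and let $r\downarrow0$. Since $X(-1)=0$, and $X$ is constant for $t\ge0$,
\begin{equation}\label{eq:X}
\sqrt{X(t)}\le C\eps\,(\sqrt{Tu}+\eta^m)\qquad\text{for all }t .
\end{equation}

\emph{Observables.} Let $t\ge0$ and $\mathsf K=\mathsf K_0$. We may take $A$ even and self-adjoint. Repeated use of \eqref{eq:hom} gives
\[
\mathcal UA=Z'_0+\I[\mathsf K,A_1],\qquad A_j=Z'_j+\I[\mathsf K,A_{j+1}],
\]
where the $Z'_j$ are block-diagonal, and all terms are even, self-adjoint and bounded in $\|\cdot\|_{\kappa_*+1}$. Since $\Delta_t(\I[\mathsf K,A_j])=\eta\,\partial_t\Delta_t(A_j)$, integration by parts yields
\begin{multline*}
\int\varphi(t-t_0)\Delta_t(\mathcal UA)\,\dd t=\sum_{j=0}^{m}(-\eta)^j\int\varphi^{(j)}(t-t_0)\,\Delta_t(Z_j')\,\dd t\\+(-\eta)^m\int\varphi^{(m)}(t-t_0)\,\Delta_t(\I[\mathsf K,A_{m+1}])\,\dd t .
\end{multline*}
By \eqref{eq:s1}, \eqref{eq:s2} and \eqref{eq:X}, this is $O(\eps(Tu+\eta^m))$, which proves \eqref{eq:resp}.

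\emph{Uniqueness and analyticity.} The decomposition $\mathcal UA=Z_0'+\I[\mathsf K,A_1]$ is available for every local $A$, and it is analytic in $\eps$. Equilibrium states vanish on the commutator by \eqref{eq:s2}. On $Z'_0$ they are given by a derivative of the analytic pressure. So they are unique at low temperature.

Changing $\beta$ amounts to rescaling $\mathsf K$. Lemma~\ref{lem:clu} and Cauchy's estimate therefore show that $P$ is jointly analytic in $(\beta,\eps)$, with $\partial_\beta^2P\asymp\varrho>0$. The entropy $P-\beta\partial_\beta P$ thus has a strictly negative derivative in $\beta$. By the implicit function theorem, the isentropic temperature is unique and analytic in $\eps$, and so is $\omega_\eps^\eq(A)$. \qed

\subsection{Optimality}\label{sec:opt}

Let $q=2$ and $\hon=n$. Let $H_0$ be the nearest-neighbour $XXZ$ model with small couplings and non-zero hopping, and let $V$ be a small positive multiple of $n$. This Hamiltonian is already block-diagonal. The initial state is stationary for every $H_\lambda$, so $\omega_t=\omega_{-1}$ for all $t$ and $\eta$.

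Take $A=h_0-g_0n$. By Lemma~\ref{lem:clu}, Laplace's method and Lemma~\ref{lem:isen},
\[
\omega^\eq_\lambda(A)=\frac{D}{2\beta_\lambda}\,\frac u{g_0}\,\big(1+O(T)\big),\qquad\frac1{\beta_\lambda}=T\,\frac{g_\lambda}{g_0}\,\big(1+O(T)\big).
\]
Hence
\[
\omega_\eps^\eq(A)-\omega_t(A)=\frac D{2g_0}\Big(\frac{g_\eps}{g_0}-1\Big)Tu+O(T^2u).
\]
Since $g_\eps-g_0\asymp\eps$, the term $Tu$ in \eqref{eq:obs} and \eqref{eq:resp} cannot be replaced by $o(Tu)$.

Now drop inversion symmetry. Consider the nearest-neighbour hopping chain with dispersion $\E_\lambda(k)=1-J\cos k-\lambda J\sin k$, where $0<J<1/2$. These Hamiltonians are free fermion models and commute with each other. So the state again does not move, and its final thermal energy density is still $u$. The isentropic value is $u\,(g_1/g_0)(1+O(T))$, with $g_1=1-\sqrt2J<g_0$. The excess energy is therefore of order $u$, and \eqref{eq:work} fails. The minimum of the band has moved, and the quasi-particles have stayed behind.

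\appendix

\section{Proof of Lemma~\ref{lem:nf}}\label{app:nf}

Put $r_j=2^{-j-2}$, $\kappa_0=\kappa+1$ and $\kappa_{j+1}=\kappa_j-2r_j$, so that $\kappa_j\downarrow\kappa$. Start from $Z^0=\Pd\Psi$ and $W^0=\Po\Psi$, and write $o_j=\|W^j\|_{\kappa_j}$.

Suppose $\|Z^j\|'_{\kappa_j}\le\gamma_0/12$, and let $B_j$ solve \eqref{eq:hom}. Then
\[
G:=[B_j,\hon+Z^j]=-W^j+\Pd[B_j,Z^j]
\]
satisfies $\|G\|_{\kappa_j}\le2o_j$, and
\[
\e^{\ad B_j}(\hon+Z^j+W^j)=\hon+Z^j+\Pd[B_j,Z^j]+Q,\qquad Q=\sum_{l\ge1}\ad_{B_j}^l\Big(\frac{W^j}{l!}+\frac G{(l+1)!}\Big).
\]
If $o_j/r_j$ is small, \eqref{eq:ad} gives $\|Q\|_{\kappa_j-r_j}\le Co_j^2/r_j$. Set $W^{j+1}=\Po Q$, and put the remaining terms into $Z^{j+1}$. Then
\[
o_{j+1}\le C2^jo_j^2,\qquad\|Z^{j+1}-Z^j\|_{\kappa_{j+1}}+\|Z^{j+1}-Z^j\|'_{\kappa_{j+1}}\le C4^jo_j\big(\|Z^j\|_{\kappa_j}'+o_j\big).
\]
For small $\|\Psi\|_{\kappa+2}$, induction gives $o_j\le8^{-j}o_0$ and $\|Z^j\|'_{\kappa_j}\le C\|\Psi\|_{\kappa+2}$. So the iteration continues, and $Z^j$ converges with the stated bound.

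By \eqref{eq:ad}, $\e^{\ad B_j}$ differs from the identity by at most $C2^jo_j$ as a map from $\|\cdot\|_{\kappa_j}$ to $\|\cdot\|_{\kappa_{j+1}}$. Hence the product converges. Convergence is uniform in complex $\Psi$, which gives analyticity. For self-adjoint $\Psi$, the $B_j$ are anti-self-adjoint. Running the $j$-th factor during a time $2^{-j-1}$ shows that $\mathcal U$ is locally generated. \qed

\section{Proof of Lemma~\ref{lem:clu}}\label{app:clu}

Write $\kappa=\kappa_*$ and $d=\gamma_0/4$. To each support $Y(\mathfrak m)$ assign, covariantly under translations, a connected \emph{hull} of size $|\mathfrak m|$ that contains it. In a cube $\Lambda$, keep the monomials whose hull lies in $\Lambda$.

Duhamel's expansion around $\hon$ writes the partition function $\Xi_\Lambda$ as a sum over closed paths $(\sigma_r)_{0\le r\le\beta}$ of configurations. A path has weight $\exp(-\int_0^\beta e(\sigma_r)\,\dd r)$, times a factor $-Z(\mathfrak m)$ for each jump. Let $z(Y)$ be the total weight of the paths for which the hulls used and the excited sites of $\sigma_0$ together cover exactly $Y$. Then $\Xi_\Lambda=\sum_{Y\subset\Lambda}z(Y)$, and $z$ factorizes over connected components. So $\Xi_\Lambda$ is the partition function of a gas of connected polymers.

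Since $Z$ is block-diagonal, a path with $Y\ne\emptyset$ has either $e(\sigma_r)=1$ throughout or $e(\sigma_r)\ge1+\gamma_0$ throughout. Split $z=z_1+z_2$ accordingly, and let $\bar e_1=1$ and $\bar e_2=1+\gamma_0$. Sites of $Y$ outside all hulls are excited at all times. Hence
\[
\e^{\kappa|Y|}\le\exp\Big(\frac\kappa\beta\int_0^\beta e(\sigma_r)\,\dd r\Big)\prod_{\text{jumps}}\e^{\kappa|\mathfrak m|}.
\]
With weights $|Z(\mathfrak m)|\e^{\kappa|\mathfrak m|}$, the total jump rate out of $\sigma$ is at most $d\,e(\sigma)$. Thus the weighted sum over paths from a given $\sigma_0$ is bounded by the survival probability of a jump process that is killed at rate at least $(1-d-\kappa/\beta)\bar e_i$. There are at most $q^{|Y|}$ choices of $\sigma_0$, so
\[
|z_i(Y)|\le C\,(q\e^{-\kappa})^{|Y|}\,\e^{-\beta(1-d)\bar e_i},\qquad i=1,2 .
\]

We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form. Suppose that $\sum_{Y'}|z(Y')|\e^{|Y'|}\le|Y|$ for every polymer $Y$, where the sum runs over the polymers $Y'$ that meet or touch $Y$. Then the cluster expansion of $\log\Xi_\Lambda$ converges absolutely, is bounded by $C|\Lambda|$, and has a limit per volume.

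At most $(2D\e)^j$ connected sets of size $j$ contain a given site. By the choice of $\kappa_*$, the condition therefore holds even for the weights $\theta z$ with complex $|\theta|\le c\,\e^{\beta(1-d)}$. Cauchy's estimate in $\theta$ gives
\[
\log\Xi_\Lambda=\sum_{Y\subset\Lambda\text{ connected}}z(Y)+O\big(|\Lambda|\,\e^{-2\beta(1-d)}\big).
\]
The weights $z_2$ contribute $O(|\Lambda|\e^{-\beta(1-d)(1+\gamma_0)})$, and $(1-d)(1+\gamma_0)\ge1+\gamma_0/2$. A one-particle path always covers a connected set. So $\sum_Yz_1(Y)$ is the trace of the Gibbs factor over the one-particle space of $\Lambda$. Divided by $|\Lambda|$, it converges to $\int\e^{-\beta(1+\hat Z)}\dd k$. All bounds are uniform in complex $Z$, which gives analyticity. \qed

\end{document}
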